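# Nagata compactification over algebraic stacks, and equivariant completion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every separated representable morphism of finite type to a quasi-compact quasi-separated algebraic stack is an open immersion followed by a proper representable morphism. In particular, equivariant completions exist for all flat, finitely presented group schemes, with no affineness, smoothness, normality or quasi-projectivity hypothesis. Over a field, the completion of a scheme can be chosen to be a scheme, which answers a question of Brion. We also show that the Néron model of any abelian variety has a normal projective equivariant completion, as conjectured by Mumford.

## 1. Introduction

### Previous results

Nagata [Nag] proved that a separated morphism of finite type between noetherian schemes is an open immersion followed by a proper morphism. Conrad, Lieblich and Olsson [CLO], building on work of Raoult, extended this to algebraic spaces. Two closely related extensions were known only in special cases.

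*Stacks.* Rydh [Ry1] compactified tame Deligne–Mumford stacks under a suitable condition, and representable morphisms between stacks with quasi-finite separated diagonal. These results do not cover stabilizers of positive dimension. In Grothendieck duality for stacks, compactifiability is therefore imposed as a hypothesis [Ne].

*Group actions.* Sumihiro [Su] constructed equivariant completions of **normal** varieties under **smooth affine** groups, with versions over a base under further hypotheses. Brion [Br, Thm. 2] treated arbitrary smooth groups over a field, acting on **normal quasi-projective** varieties, and asked whether quasi-projectivity can be dropped. Nath [Nat] compactified isotrivial reductive group schemes.

For non-affine group schemes, Kollár writes that "very little seems to be known" [Ko2, 6.5]. The basic case is a conjecture attributed to Mumford, which we take in the form stated in [Ko2]: the Néron model of an abelian variety has a normal projective equivariant completion. It was known for semi-abelian reduction [MN], and over bases of equal characteristic zero by the minimal model program [Ko2, Cor. 4].

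### New results

**Theorem A.** *Let $S$ be a quasi-compact quasi-separated algebraic stack. Let $X\to S$ be separated, of finite type, and representable by algebraic spaces. Then there is an open immersion $X\hookrightarrow\overline X$ over $S$ with $\overline X\to S$ proper and representable.*

There is no hypothesis on the stabilizers or the characteristic. Applying Theorem A to $[X/G]\to\mathbf BG$ gives the following.

**Corollary B.** *Let $B$ be a quasi-compact quasi-separated algebraic space and $G$ a flat, finitely presented group algebraic space over $B$. Every separated algebraic space of finite type over $B$ with a $G$-action has an equivariant open immersion into a proper algebraic space over $B$ with a $G$-action.*

**Theorem C.** *Let $G$ be a group scheme of finite type over a field and $X$ a separated $G$-scheme of finite type. Then $X$ has an equivariant dense open immersion into a proper $G$-scheme $\overline X$. If $G$ is smooth and $X$ is a normal variety, then $\overline X$ can be taken to be a normal variety.*

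**Theorem D.** *Let $B$ be an integral Dedekind scheme and $G$ a smooth separated $B$-group scheme of finite type. Then $G$ has a $(G\times_BG)$-equivariant dense open immersion into a flat projective $B$-scheme $\overline G$. If $B$ is excellent, or the generic fibre of $G$ is an abelian variety, then $\overline G$ can be taken normal.*

Theorem C answers Brion's question. Theorem D proves Mumford's conjecture in all characteristics and for all reduction types. We also obtain a Chow lemma over arbitrary stacks of finite presentation over $\mathbb Z$ (Theorem 5.1). We do not claim that $X$ is dense in every fibre of $\overline X$; compare the counterexample to fibrewise dense projective completion in [Nat].

### Method

The classical proofs glue compactifications of quasi-projective open subsets. Over a stack, such open subsets need not cover $X$. We argue by contraction instead.

In §3 we show that $X$ is compactifiable if a blow-up of $X$ and its centre are. We modify a compactification of the blow-up along its boundary until the closure of the exceptional divisor satisfies Artin's contraction criterion. The contraction is canonical, so it descends to the stack.

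This reduces Theorem A to compactifying some dense open substack. For affine stabilizers, that follows from Chevalley's theorem on homogeneous spaces. For general stabilizers one must also extend torsors under abelian schemes, which we do in §4. The two cases are combined in §5.

### Conventions

Stacks are algebraic stacks in the sense of [SP]. In §2 they are noetherian, and in §§3–5 they are of finite presentation over $\mathbb Z$. Closures, images and density are schematic.

An *$S$-space* is a stack that is representable, separated and of finite type over $S$. A *compactification* of an $S$-space is a proper $S$-space containing it as a dense open substack. After a blow-up, the boundary is the support of an effective Cartier divisor.

A morphism of $S$-spaces is *quasi-projective* if it has a relatively ample line bundle, and *projective* if it is also proper. We use two standard facts.

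**(F1)** Quasi-projective morphisms are stable under composition, and quasi-finite morphisms of $S$-spaces are quasi-projective. A quasi-projective morphism $h$ with ample bundle $L$ has a projective compactification with an ample bundle extending a power of $L$. Indeed, the source embeds in $\mathbb P(\mathcal F)$ for a coherent $\mathcal F\subset h_*L^n$, since quasi-coherent sheaves on noetherian stacks are unions of their coherent subsheaves.

**(F2)** Let $V\subset Y$ be dense and open. A *$V$-admissible blow-up* is the blow-up of a coherent ideal that is trivial on $V$. It contains $V$ as a dense open substack and has a relatively ample bundle that is trivial on $V$. A composite of admissible blow-ups is an admissible blow-up. Indeed, for $\pi:Y_1=\mathrm{Bl}_IY\to Y$ and $n\gg0$, we have $\mathrm{Bl}_JY_1=\mathrm{Bl}_{IJ'}Y$, where $J'=\pi_*(JI^n\mathcal O_{Y_1})\subset I^n$.

The *strict transform* of $\Gamma\to Y$ under a $V$-admissible blow-up $Y_1\to Y$ is the closure of $\Gamma_V$ in $\Gamma\times_YY_1$.

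## 2. Blow-ups of stacks

Flatification for stacks is due to Rydh; see [Ry5], and also [McQ], for proper morphisms. The non-proper case appears to be unpublished, so we prove what we need, following Rydh's method of smooth dévissage [Ry3].

Fix a stack $Y$ and a dense open substack $V\subset Y$.

**Lemma 2.1.** *Let $U\to Y$ be smooth, representable and of finite type. Let $I\subset\mathcal O_U$ be a coherent ideal that is trivial over $V$. There is a $V$-admissible blow-up $Y_1\to Y$ such that, with $U_1=U\times_YY_1$, the ideal $I\mathcal O_{U_1}$ is invertible on an open substack dense in every fibre of $U_1\to Y_1$. In particular, if $U\to Y$ is étale, it is invertible everywhere.*

*Proof. The étale case.* Let $q:U\to Y$ be étale. By generic finiteness and noetherian induction, there are open substacks
$$V=W_0\subset W_1\subset\dots\subset W_n=Y \tag{2.1}$$
such that $q$ is finite of constant degree over each reduced stratum $W_i\setminus W_{i-1}$. This property survives base change. By induction, it suffices to assume $I$ invertible over $W_{i-1}$ and to make it invertible over $W_i$, using a centre disjoint from $W_{i-1}$. Centres extend by taking closures, so we may assume $Y=W_i$.

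Regard $I^{-1}=\mathcal Hom(I,\mathcal O_U)$ as a fractional ideal, and put $K=I\cdot I^{-1}\subset\mathcal O_U$. This ideal is trivial over $W_{i-1}$, so $V(K)\to Y$ is finite. Let
$$\mathfrak a=\mathrm{Fitt}_0\big(q_*(\mathcal O_U/K)\big).$$
Take the strict henselization of a smooth chart of $Y$ at a point of the stratum. There, each point of the fibre of $q$ lies on a unique section $\sigma_l$. Hence $q_*(\mathcal O_U/K)=\bigoplus_l\mathcal O/\sigma_l^*K$ and $\mathfrak a=\prod_l\sigma_l^*K$. A factor of an invertible fractional ideal is invertible. So blowing up $\mathfrak a$ makes $K$ invertible, and therefore also $I$.

*The general case.* Factor $U\to Y$ through $\Pi=\pi_0(U/Y)$. The map $\Pi\to Y$ is étale, representable and of finite type, and $U\to\Pi$ is smooth and surjective with geometrically connected fibres ([LMB, 6.8], [Ro, 2.5.2]).

By [Ry3, Thm. 6.3], there is a smallest ideal $J\subset\mathcal O_\Pi$ with $I\subset J\mathcal O_U$, and its formation commutes with every base change. Call it the *content* of $I$. It is trivial over $V$. By the étale case we may blow up $Y$ and assume $J$ invertible.

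Write $I=J\cdot I'$, and let $J'$ be the content of $I'$. Minimality gives $J\subset JJ'$, so $J'$ is the unit ideal. By base change to points, $V(I')$ contains no fibre of $U\to\Pi$. These fibres are integral, so $U\setminus V(I')$ is the required open substack. ∎

**Corollary 2.2.** *Let $\Gamma$ be a $Y$-space.*

*(a) If $\Gamma_V\to V$ is an isomorphism, then the strict transform of $\Gamma\to Y$ under some $V$-admissible blow-up is an open immersion. If moreover $\Gamma\to Y$ is proper, this blow-up factors through $\Gamma$.*

*(b) If $\Gamma_V\to V$ is quasi-finite, then the strict transform under some $V$-admissible blow-up is quasi-finite.*

*Proof.* Let $U\to Y$ be a smooth cover by an affine scheme. Over $U$, the assertions about strict transforms are [RG, I, 5.7.10–5.7.11]. They give an admissible blow-up $U^*=\mathrm{Bl}_IU$ whose strict transform $\Gamma^*\to U^*$ has the required property.

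Lemma 2.1 gives a blow-up $Y_1\to Y$ and an open $U'\subset U\times_YY_1$ that surjects onto $Y_1$ and maps to $U^*$. The pull-back to $U'$ of the strict transform of $\Gamma$ is the closure in $\Gamma^*\times_{U^*}U'$ of the part over $V$. So it is open in $U'$, respectively quasi-finite over $U'$. Both properties descend to $Y_1$.

Finally, a proper dense open immersion is an isomorphism. ∎

**Corollary 2.3.** *Let $X$ be an $S$-space, $V\subset X$ a dense open substack, and $P$ a compactification of $V$. There are a $V$-admissible blow-up $X'\to X$ and a morphism $X'\to P$ that extends the identity of $V$ and has a relatively ample bundle trivial on $V$.*

*Proof.* Let $\Gamma$ be the closure of $V$ in $X\times_SP$. Both projections are isomorphisms over $V$, and $\Gamma\to X$ is proper. By Corollary 2.2(a), an admissible blow-up $\Gamma_1$ of $\Gamma$ is open in an admissible blow-up $P_1$ of $P$. By the same result, an admissible blow-up $X'\to X$ factors through $\Gamma_1$. A bundle that is ample for $X'\to X$ is ample for $X'\to\Gamma_1$. Now apply (F2) to $X'\to\Gamma_1\subset P_1\to P$. ∎

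## 3. Compactifiability descends along blow-ups

### Thickenings

**Lemma 3.1.** *Let $X_0\subset X$ be a nilpotent thickening of $S$-spaces, and $j:X_0\to\overline X_0$ a compactification with $j$ affine. Then $X$ has a compactification that is a nilpotent thickening of $\overline X_0$, extending the given thickening. In particular, $X$ is compactifiable if $X_{\rm red}$ is.*

*Proof.* We descend the argument of [CLO, §2.1]. Affineness is insensitive to nilpotents, so we may assume that the ideal $I$ of $X_0$ has square zero. Write $j_*I$ as the union of its coherent subsheaves $M_\alpha$ extending $I$. Let $\mathrm{Ex}(-,M)$ denote the groupoid of square-zero extensions by $M$ over $S$. We claim that restriction is an equivalence
$$\operatorname{colim}_\alpha \mathrm{Ex}(\overline X_0,M_\alpha)\longrightarrow \mathrm{Ex}(X_0,I).$$

Suppose $S$ is an algebraic space. Isomorphism classes and automorphisms are then given by $\mathrm{Ext}^1$ and $\mathrm{Ext}^0$ from the cotangent complex. These groups commute with filtered colimits of quasi-coherent modules [CLO, §2.1], and $Rj_*I=j_*I$. This proves the claim in that case.

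In general, choose a smooth affine cover $U\to S$. The groupoids over $S$ are groupoids of descent data. These are finite limits of the groupoids over $U$, $U\times_SU$ and $U\times_SU\times_SU$, and finite limits commute with filtered colimits. This proves the claim.

An extension of $\overline X_0$ by the coherent module $M_\alpha$ is proper over $S$. It contains $X$ densely because $M_\alpha\subset j_*I$. ∎

### Contractions

A *contraction square* is a commutative square of $S$-spaces
$$\begin{array}{ccc}F&\hookrightarrow&Y\\ {\scriptstyle f}\downarrow&&\downarrow{\scriptstyle g}\\ Z&\hookrightarrow&T\end{array}$$
in which the horizontal maps are closed immersions, $g$ is proper and is an isomorphism over $T\setminus Z$, $g^{-1}|Z|=|F|$, and
$$\mathcal O_T=g_*\mathcal O_Y\times_{f_*\mathcal O_F}\mathcal O_Z .$$
This notion is stable under flat base change on $T$.

**Lemma 3.2.** *A contraction square is a pushout in the category of $S$-spaces.*

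*Proof.* Let $Y\to W$ and $Z\to W$ be morphisms of $S$-spaces that agree on $F$. Let $\Gamma$ be the image of $Y\sqcup Z$ in $T\times_SW$. The projection $h:\Gamma\to T$ is proper, and each geometric fibre is a single point. So $h$ is finite.

The algebra $h_*\mathcal O_\Gamma$ embeds in $g_*\mathcal O_Y\times\mathcal O_Z$. It lies in the fibre product $\mathcal O_T$, since the two maps $F\to\Gamma$ agree. Thus $h$ is an isomorphism, and $\Gamma$ is the graph of the required map. The map is unique because $Y\sqcup Z\to T$ is schematically dominant and $W$ is separated over $S$. ∎

Below, $mF$ is the $m$-th multiple of a Cartier divisor $F$, viewed as a closed substack. We identify the small étale sites of an algebraic space and of its thickenings.

**Lemma 3.3.** *Let $Y$ and $Z$ be proper $S$-spaces, $F\subset Y$ an effective Cartier divisor, and $f:F\to Z$ a surjective morphism. Assume:*

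*(i) the conormal bundle $N=\mathcal O_F(-F)$ is $f$-ample;*

*(ii) after base change to a smooth affine cover $U$ of $S$, the image of $\mathcal O_Z\to f_*\mathcal O_F$ lies in the image of $f_*\mathcal O_{mF}$ for every $m\geq1$.*

*Then there is a contraction square with $T$ proper over $S$.*

*Proof.* Suppose first that $S=U$. By (i), $R^1f_*(\mathcal M\otimes N^m)=0$ for each coherent $\mathcal M$ and $m\gg0$. Artin's theorem [Ar, Cor. 6.10] states that this vanishing and (ii) give a proper morphism $g_0:Y\to T_0$ of algebraic spaces of finite type over $\mathbb Z$ that contracts $F$ set-theoretically along $f$. That is, $Z_{\rm red}$ is closed in $T_0$ with preimage $|F|$, the map $g_0$ induces $f_{\rm red}$, and $g_0$ is an isomorphism elsewhere.

We now correct the structure sheaf. Let $T_1=\operatorname{Spec} g_{0*}\mathcal O_Y$, and let $Z_1\subset T_1$ be the image of $F$. As a sheaf on the étale site of $Z_{\rm red}$, the ring $\mathcal O_{Z_1}$ is the image of $g_{0*}\mathcal O_Y$ in $f_*\mathcal O_F$. By the Mittag-Leffler form of the theorem on formal functions, this is also the image of $f_*\mathcal O_{mF}$ for $m\gg0$. So (ii) shows that $f$ factors through a finite surjection $Z_1\to Z$.

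By [Ar, Thm. 6.1] or [CLO, Thm. 2.2.2], the pinching $T=T_1\sqcup_{Z_1}Z$ exists and is of finite type over $\mathbb Z$. The map $T_1\to T$ is finite and is an isomorphism away from the closed subspace $Z$, and $\mathcal O_T=\mathcal O_{T_1}\times_{\mathcal O_{Z_1}}\mathcal O_Z$. The space $T$ is separated, since $Y\to T$ is proper and surjective. We thus have a contraction square over $\mathbb Z$. Lemma 3.2 gives a map $T\to U$, which is proper because $Y\to U$ is.

For general $S$, construct $T_U$ over $U$. Its two pull-backs to $U\times_SU$ are pushouts of the same diagram, by Lemma 3.2. They are therefore uniquely isomorphic, and the cocycle condition holds. So $T_U$ descends to $S$. ∎

### Dilatations

Let $Y$ be an $S$-space, $X'\subset Y$ an open substack, and $F\subset Y$ an effective Cartier divisor in which $E=F\cap X'$ is dense. Put $N=\mathcal O_F(-F)$. Then $nE$ is dense in $nF$, because $\mathcal O_{nF}$ is filtered by line bundles on $F$.

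A *boundary divisor* on $F$ is an effective Cartier divisor on $F$ disjoint from $E$. Suppose that $D$ is a boundary divisor with support $F\setminus E$. Let $Y_r$ be the blow-up of $Y$ along the closed substack $rD\subset F$, and let $F_r$ be the strict transform of $F$.

Part (a) of the next lemma is the classical way to make a divisor contractible; see for example [Sch, §10]. Parts (b) and (c) will remove the infinitesimal obstructions.

**Lemma 3.4.** *Let $C$ be a boundary divisor on $F$, and let $n\ge1$.*

*(a) The strict transform of $F$ in $\mathrm{Bl}_CY$ is a Cartier divisor isomorphic to $F$, with conormal bundle $N(C)$. In particular $F_r\cong F$, with conormal bundle $N(rD)$.*

*(b) For $r\gg0$, the divisor $C$ is the restriction of a boundary divisor on $nF_r$.*

*(c) Let $W\subset W'$ be a nilpotent thickening of $S$-spaces. Let $f:F\to W$ and $h:nE\to W'$ agree on $E$. For $r\gg0$, there is a morphism $nF_r\to W'$ extending both.*

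*Proof.* Work on an affine chart $\operatorname{Spec}A$ of $Y$ on which $F=V(x)$, $C=V(x,c)$ and $D=V(x,d)$.

(a) The sequence $(x,c)$ is regular. The strict transform lies in the chart $A[t]/(ct-x)$, where it is $V(t)$. The assertions follow from $t=x/c$.

(b) Near $F_r$ we have $x=d^rt$ and $F_r=V(t)$. For $r\gg0$ we have $d^r\in(x,c)$, say $d^r=\alpha c+\beta x$. Then $d^r(1-\beta t)=\alpha c$. So the ideal $(x,c)$ of $C$ pulls back to $(c)$ near $F_r$. The element $c$ is a non-zero-divisor on $F_r$, hence on $nF_r$.

(c) An extension is unique, so by descent we may assume $S$ affine. The ring of $nF_r$ is the subring of $A[1/d]/(x^n)$ generated by $A$ and $x/d^r$. These subrings increase with $r$, and their union is the image of $A+xA[1/d]$. This union consists of exactly those functions on $nE$ whose restriction to $E$ extends to $F$.

We must show that the pull-back under $h$ of $f^{-1}\mathcal O_{W'}$ lies in $\mathcal O_{nF_r}$. It lies in the union just described, because $h|_E$ extends to $f$. We can cover $W'$ and $F$ by finitely many compatible affine étale charts, and the rings of the charts of $W'$ are finitely generated. So all sufficiently large $r$ work. ∎

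### The descent theorem

**Proposition 3.5.** *Let $X$ be an $S$-space and $I\subset\mathcal O_X$ a coherent ideal with $X\setminus V(I)$ dense. If $X'=\mathrm{Bl}_IX$ and $V(I)_{\rm red}$ are compactifiable, then so is $X$.*

*Proof.* Let $p:X'\to X$ be the blow-up and $E$ its exceptional divisor. After replacing $I$ by a power, we have $p_*\mathcal O(-mE)=I^m$ for all $m\ge1$. Put $Z_m=V(I^m)$ and $Z=Z_1$. The ring $p_*\mathcal O_{X'}\times_{p_*\mathcal O_{mE}}\mathcal O_{Z_m}$ is an extension of $\mathcal O_{Z_m}$ by $I^m$, so it equals $\mathcal O_X$. Hence
$$\begin{array}{ccc}mE&\hookrightarrow&X'\\ \downarrow&&\downarrow\\ Z_m&\hookrightarrow&X\end{array}\tag{3.1}$$
is a contraction square for every $m\geq 1$. Its vertical maps are surjective.

**Step 1: compactifying $E\to Z$.** By Lemma 3.1, $Z$ has a compactification $\overline Z$, and we may take its boundary to be a Cartier divisor $\Delta$. Choose a compactification $Y$ of $X'$. After blowing up, its boundary is a Cartier divisor $\partial$, and $E$ extends to an effective Cartier divisor $\widetilde E$. Both divisors pull back under further $X'$-admissible blow-ups. Let $F$ be the closure of $E$ in $Y$.

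The bundle $\mathcal O_E(-E)$ is ample over $Z$. By (F1), $E$ has a compactification $P$ that is projective over $\overline Z$, with an ample bundle extending a power of $\mathcal O_E(-E)$. Apply Corollary 2.3 to $E\subset F$ and $P$, and blow up the resulting centre in $Y$. After this replacement, $E\to Z$ extends to $f:F\to\overline Z$, and there is an $f$-ample bundle $L$ with
$$L|_E\cong\mathcal O_E(-kE)\quad\text{for some }k\ge1.$$

Next we make $F$ Cartier without changing it. Locally write $\widetilde E=V(x)$ and $\partial=V(y)$ in $\operatorname{Spec}A$. For $m\gg0$, the ideal of $F$ is $(x:y^m)$. Blow up $\widetilde E\cap m\partial$. The total transform of $\widetilde E$ minus the exceptional divisor is an effective Cartier divisor. It is given by $t=0$ in the chart $A[t]\subset A[1/y]$, where $t=x/y^m$.

If $ay^m=bx$, then $a=bt$. So $A[t]/(t)$ is a quotient of $A/(x:y^m)$. The two rings agree after inverting $y$, which is a non-zero-divisor on $A/(x:y^m)$. They are therefore equal. So we may assume that $F$ is Cartier. Put $N=\mathcal O_F(-F)$.

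Since $E\to Z$ is proper and $E$ is dense in $F$, we have $f^{-1}(Z)=E$. Thus $D=f^*\Delta$ is a boundary divisor with support $F\setminus E$. The trivialization of $L\otimes N^{-k}$ on $E$ extends to a section of $L\otimes N^{-k}(sD)$ for $s\gg0$. The zero locus of this section is a boundary divisor $C$, and $N^k(C)\cong L(sD)$ is $f$-ample.

**Step 2: making the conormal bundle ample.** By Lemma 3.1, there is a compactification $\overline Z_k$ of $Z_k$ that thickens $\overline Z$. Take $r\gg0$. By Lemma 3.4, the map $kE\to Z_k$ extends to $kF_r\to\overline Z_k$, and $C$ and $D$ extend to boundary divisors $C'$ and $D'$ on $kF_r$.

Apply Lemma 3.4(a) to the Cartier divisor $kF_r\subset Y_r$ and to $C'$. We obtain a compactification $Y'$ of $X'$ and a Cartier divisor $F'\cong kF_r$ extending $kE$. The conormal bundle of $F'$ restricts on $F_r\cong F$ to $N^k(krD+C)$, which is $f$-ample. Ampleness is insensitive to nilpotents, so the conormal bundle of $F'$ is ample over $\overline Z_k$.

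Replace $(I,E,Z,\overline Z,Y,F,D)$ by $(I^k,kE,Z_k,\overline Z_k,Y',F',D')$. We now have the following.

- The bundle $N$ is $f$-ample.
- The inclusion $Z\to\overline Z$ is affine.
- The boundary divisor $D$ has support $F\setminus E$, and $\mathcal O(D)|_{F_{\rm red}}$ is pulled back from $\overline Z_{\rm red}$.

**Step 3: lifting functions.** Filter $\mathcal O_F$ by the powers of its nilradical. Serre vanishing and the projection formula, applied to the graded pieces, give an $n\geq1$ such that
$$R^1f_*\big(N^m(sD)\big)=0\qquad\text{for all }m\ge n\text{ and all }s\in\mathbb Z. \tag{3.2}$$
Choose a compactification $\overline Z_n$ of $Z_n$ that thickens $\overline Z$. By Lemma 3.4(c), there is an $r$ for which $nE\to Z_n$ extends to $nF_r\to\overline Z_n$.

We check the hypotheses of Lemma 3.3 for $F_r\subset Y_r$ and $f$. The conormal bundle $N(rD)$ is $f$-ample. Local sections of $\mathcal O_{\overline Z}$ lift to $\mathcal O_{\overline Z_n}$, hence to $f_*\mathcal O_{nF_r}$. The exact sequences
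$$0\to N^m(mrD)\to\mathcal O_{(m+1)F_r}\to\mathcal O_{mF_r}\to0$$
and (3.2) show that they then lift to $f_*\mathcal O_{mF_r}$ for every $m$. So there is a contraction $g:Y_r\to T$ of $F_r$ onto $\overline Z$, with $T$ proper over $S$.

**Step 4: recovering $X$.** Let $T^\circ=T\setminus g(Y_r\setminus X')$. Since $f$ is surjective and $f^{-1}(Z)=E$, we have $T^\circ\cap\overline Z=Z$ and $g^{-1}(T^\circ)=X'$. Thus $T^\circ$ is a contraction of $X'$ along $E\to Z$. By (3.1) and Lemma 3.2, $T^\circ\cong X$. Its closure in $T$ is a compactification of $X$. ∎

**Corollary 3.6.** *Let $X$ be an $S$-space. Suppose that every integral closed substack of $X$ has a non-empty compactifiable open substack. Then $X$ is compactifiable.*

*Proof.* We use noetherian induction on $|X|$. By Lemma 3.1 we may assume $X$ reduced. Taking disjoint open substacks of the irreducible components, we obtain a compactifiable dense open $V\subset X$. By Corollary 2.3 and (F1), some $V$-admissible blow-up of $X$ is compactifiable. Its reduced centre is compactifiable by induction. Apply Proposition 3.5. ∎

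## 4. Extending abelian torsors

A torsor under an abelian scheme over a stack is proper, but it need not be projective. An example is $\operatorname{Spec}k\to\mathbf BA$ for a non-zero abelian variety $A$. So (F1) cannot be used to compactify such a torsor when it is defined only over an open substack. The following result replaces it.

**Proposition 4.1.** *Let $S$ be normal and integral, and let $S^\circ\subset S$ be a regular dense open substack. Let $G\to S$ be a semi-abelian scheme acting on a projective $S$-space $\overline A$. Suppose that $A=G|_{S^\circ}$ is an abelian scheme, and that $\overline A|_{S^\circ}$ is $A$ with its translation action.*

*Let $P^\circ\to S^\circ$ be an $A$-torsor, and $U\to S$ a smooth cover by a quasi-compact scheme. Then the $S$-space $P^\circ$ has a compactification $P$ such that $P_U\to U$ is projective.*

We need two lemmas. The first is a Néron mapping property over normal bases of any dimension.

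**Lemma 4.2.** *Let $U$ be a normal scheme, and $G\to U$ a semi-abelian scheme that is abelian over a dense open $U^\circ$. Let $T\to U$ be a smooth algebraic space with geometrically connected fibres and a section $e$. Every $U$-morphism $c:T|_{U^\circ}\to G$ with $c\circ e=0$ extends to $T$.*

*Proof.* Let $\Gamma\subset T\times_UG$ be the closure of the graph of $c$. Since $T$ is normal, it suffices to show that the birational map $\Gamma\to T$ is proper and quasi-finite.

*Properness.* Let $R$ be a discrete valuation ring with fraction field $K$, and let $\operatorname{Spec}R\to U$ send the generic point into $U^\circ$. The Néron mapping property extends $c_K$ to a map from $T_R$ to the Néron model of $G_K$. The fibres of $T_R$ are connected and $e$ maps to zero. So this map lands in the identity component, which is $G_R$ by [BLR, 7.4/3]. Hence every $R$-point of $T$ whose generic point lies over $U^\circ$ lifts to $\Gamma$. The valuative criterion, which may be tested with generic points in a dense open subspace, shows that $\Gamma\to T$ is proper.

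*Extension after modifying $U$.* By Corollary 2.2(a), $c$ extends to $\mathrm{Bl}_IT$ for an ideal $I$ that is trivial over $U^\circ$. Apply Lemma 2.1 to $T\to U$ and normalize. We obtain a proper birational map $U_1\to U$, with $U_1$ normal, such that $c$ extends to a fibrewise dense open subspace of $T_1=T\times_UU_1$. This subspace contains the part over $U^\circ$, and hence all points of codimension at most one.

Weil's extension theorem [BLR, 4.4/1] applies to exactly this situation: a normal base, a smooth source, a smooth separated group scheme as target, and a map defined fibrewise densely and in codimension one. Applied étale locally on $T_1$, it extends $c$ to $c_1:T_1\to G$. By density, $c_1\circ e=0$.

*Quasi-finiteness.* Let $u$ be a geometric point of $U$, and $M$ the reduced fibre of $U_1$ over $u$. It is proper, and it is connected because $U$ is normal. The map $c_1:M\times T_u\to G_u$ contracts $M\times\{e\}$. Since $T_u$ is irreducible, the rigidity lemma shows that it contracts $M\times\{t\}$ for every $t\in T_u$. As $T_1\to\Gamma$ is surjective, every geometric fibre of $\Gamma\to T$ is a single point. ∎

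For a smooth morphism $T\to S$, a *model over $T$* is a compactification of the $T$-space $P^\circ_T$. Morphisms of models are required to extend the identity of $P^\circ_T$, so they are unique when they exist. Consequently, a model descends along a smooth cover as soon as its two pull-backs are isomorphic.

**Lemma 4.3.** *Let $\Pi\to S$ be étale, representable and surjective, but not necessarily separated. Let $Q$ be a model over $\Pi$. There is a model $P$ over $S$ with a projective morphism of models $P_\Pi\to Q$.*

*Proof.* We first prove a comparison statement.

$(*)$ *Let $T\to S$ be étale, with an étale cover $T'\to T$ that is representable over $S$. Let $P$ be a model over $S$ and $Q'$ a model over $T$. After a $P^\circ$-admissible blow-up of $P$, there is a projective morphism of models $P_T\to Q'$.*

Corollary 2.3 gives an admissible ideal $I$ on $P_T$ and a projective morphism $\mathrm{Bl}_IP_T\to Q'$. Lemma 2.1, applied to $P_{T'}\to P$, gives a blow-up $P_1\to P$ that makes $I$ invertible on $(P_1)_T$. The induced map $(P_1)_T\to\mathrm{Bl}_IP_T$ is projective, because $(P_1)_T\to P_T$ is. This proves $(*)$.

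By $(*)$, it suffices to construct some model over $S$. Choose a filtration (2.1) for $\Pi\to S$, starting at $S^\circ$. By induction we may assume the following: there is a model $P_W$ over an open $W\supset S^\circ$, and $\Pi$ is finite of degree $d\geq1$ over $Z=(S\setminus W)_{\rm red}$.

From the fibre power $\Pi^d$ over $S$, remove the closed set of tuples that lie over $Z$ and have two equal coordinates. Call the result $\Pi'$. It is an étale cover of $S$ with an action of the symmetric group $\mathfrak S_d$, and over $Z$ it is an $\mathfrak S_d$-torsor.

The closure of the diagonal copy of $P^\circ_{\Pi'}$ in
$$\mathrm{pr}_1^*Q\times_{\Pi'}\cdots\times_{\Pi'}\mathrm{pr}_d^*Q$$
is $\mathfrak S_d$-equivariant. It therefore defines a model $Q'$ over $S'=[\Pi'/\mathfrak S_d]$.

Put $W'=W\times_SS'$. By $(*)$ over $W$, we may assume that there is a projective morphism $(P_W)_{W'}\to Q'_{W'}$. By (F1), it extends to a projective morphism $P'\to Q'$. Here $P'$ is a model over $S'$ that agrees with $P_W$ over $W'$.

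The stack $\Pi'\times_S\Pi'$ is covered by its open part over $W$ and by the graphs of the permutations, which are also open. On each of these pieces, the two pull-backs of $P'_{\Pi'}$ are isomorphic models. The isomorphisms glue by uniqueness. So $P'_{\Pi'}$ descends to $S$. ∎

*Proof of Proposition 4.1.* Let $U^\circ\subset U$ be the preimage of $S^\circ$. Over a generic point of $U$, the torsor has a point over a finite separable extension, with conjugates $z_1,\dots,z_n$. The formula $\psi(z)=\sum_i(z-z_i)$ defines a map to $A$ satisfying
$$\psi(a+z)=na+\psi(z). \tag{4.1}$$
After taking multiples, we may use the same $n$ on all components of $U$.

A rational map from a regular scheme to an abelian scheme is defined everywhere [BLR, 8.4/6]. Applying this étale locally on $P^\circ_U$, we extend $\psi$ to a morphism $P^\circ_U\to A_{U^\circ}$. It still satisfies (4.1), so it is finite.

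Let $Q_U$ be the normalization of $\overline A_U$ in $P^\circ_U$, taken along $\psi$. It is finite over $\overline A_U$, so it is a projective model over $U$.

Put $\Pi=\pi_0(U/S)$ and $T=U\times_\Pi U$. The first projection $T\to U$ is smooth with geometrically connected fibres, and the diagonal $e$ is a section. By (4.1), the difference $\mathrm{pr}_1^*\psi-\mathrm{pr}_2^*\psi$ is invariant under $A$. It is therefore a section $c\in A(T|_{U^\circ})$, and $c\circ e=0$. By Lemma 4.2, $c$ extends to an element of $G(T)$.

Translation by $c$ is an automorphism of $\overline A_T$ that carries $\mathrm{pr}_2^*\psi$ to $\mathrm{pr}_1^*\psi$. Normalization commutes with smooth base change, so $\mathrm{pr}_1^*Q_U$ and $\mathrm{pr}_2^*Q_U$ are isomorphic models. Thus $Q_U$ descends to a model $Q$ over $\Pi$. Lemma 4.3 gives a model $P$ over $S$ with $P_U$ projective over $Q_U$, hence over $U$. ∎

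## 5. A Chow lemma

**Theorem 5.1.** *Let $S$ be a stack of finite presentation over $\mathbb Z$, and $U\to S$ a smooth cover by a quasi-compact scheme. Let $X$ be an integral $S$-space. Then the blow-up of $X$ in some non-zero ideal has a compactification $P$ such that $P_U\to U$ is projective.*

Call an integral $S$-space *good* if some non-empty open substack has a compactification that is projective after base change to $U$. By Corollary 2.3 and (F1), $X$ is good if and only if it satisfies the conclusion of the theorem.

The next lemma adapts Brion's use of Hilbert schemes in [Br, §5].

**Lemma 5.2.** *Let $X'\to X$ be a proper surjection of integral $S$-spaces. If $X'$ is good, then so is $X$.*

*Proof.* After blowing up $X'$, we may assume that it has a compactification $P$ with $P_U$ projective. Let $X^\circ\subset X$ be a non-empty open substack over which $X'$ is flat. The map $X'\to X\times_SP$ is a proper monomorphism, hence a closed immersion. Its restriction over $X^\circ$ defines a morphism
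$$X^\circ\to\mathrm{Hilb}(P/S),\qquad x\mapsto X'_x .$$
This is a monomorphism. Indeed, if $x,y:T\to X^\circ$ define the same subspace of $P_T$, then they agree on its faithfully flat cover $X'_x\to T$, so $x=y$.

Let $H$ be the image of $X^\circ$. The scheme $\mathrm{Hilb}(P_U/U)$ is a disjoint union of projective $U$-schemes, and $X^\circ_U$ is quasi-compact. Hence $H_U$ is projective over $U$. The map $X^\circ\to H$ is quasi-finite, so (F1) completes the proof. ∎

We use the following consequence of Alexeev's work on degenerations.

**(F3)** *Let $A$ be a principally polarized abelian variety over a finitely generated field $K$. After a finite extension of $K$, there are an integral projective $\mathbb Z$-scheme $B$ with function field $K$, a semi-abelian scheme $G\to B$, and an action of $G$ on a projective $B$-scheme $\overline A$, whose generic fibre is $A$ acting on itself.*

Indeed, after a finite extension, $A$ and a theta divisor define a point of a moduli stack of stable semiabelic pairs that is proper over $\mathbb Z$ [Al, §5.10]. This stack has a proper cover by a projective scheme [Ol]. Lift the point after a further finite extension, take a projective model of $K$ that maps to this cover, and pull back the universal pair.

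We also use that an integral stack has a non-empty open substack that is a gerbe over an integral affine scheme ([LMB, 11.5], [SP, Tag 06RC]).

*Proof of Theorem 5.1.* Replace $S$ by the image of $X$. Then $S$ is integral and $X\to S$ is dominant.

**Step 1.** *There is a proper surjective integral $S$-space $S'$ with affine generic stabilizer such that $S'_U\to U$ is projective.*

Over a finite extension $K$ of its field of definition, the generic gerbe of $S$ becomes $\mathbf BG_0$ for an algebraic group $G_0$. Enlarging $K$, we may assume the following.

- The reduced neutral component $H$ of $G_0$ is a smooth connected subgroup.
- There is a surjection $H\to A$ with affine kernel $H'$, where $A$ is a principally polarized abelian variety. This follows from Chevalley's structure theorem, since over $\overline K$ every abelian variety is isogenous to a principally polarized one.
- There are $B$, $G$ and $\overline A$ for $A$, as in (F3).

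The map from $\mathbf BH$ to the generic gerbe of $S$ is finite, representable and surjective. Spread out $H\to A$ and this map over a small regular open $B^\circ\subset B$. We obtain a regular integral stack $S_1^\circ=\mathbf B_{B^\circ}H$ that is a quasi-finite $(S\times B)$-space.

Let $S_1$ be the normalization of $S\times B$ in $S_1^\circ$. It is normal, integral and finite over $S\times B$. By Zariski's main theorem, it contains $S_1^\circ$ as a dense open substack. The map $S_1\to S$ is projective and surjective.

Now $P^\circ=\mathbf B_{B^\circ}H'\to S_1^\circ$ is an $A$-torsor. Apply Proposition 4.1 over $S_1$, with the cover $U\times_SS_1$ and the pull-backs of $G$ and $\overline A$. The resulting compactification $S'$ of $P^\circ$ has the required properties.

**Step 2.** Choose a point of $X\times_SS'$ lying over the generic points of both factors, and let $X'$ be its reduced closure. The map $X'\to X$ is proper and surjective. By Lemma 5.2, it suffices to show that $X'$ is good.

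Choose a non-empty open $S''\subset S'$ that is a gerbe over an integral affine scheme $M''$. Shrink $X'$ so that it maps to $S''$ and is a gerbe over an integral affine scheme $M$. By Lemma 5.2, we may shrink further and pull back along a finite cover of $M$. So we may assume that the gerbe $X'$ is neutral. Then
$$X'=\mathbf B_MH_1,\qquad S''\times_{M''}M=\mathbf B_MG_1$$
for suitable group spaces $H_1$ and $G_1$. At the generic point of $M$, the group $G_1$ is affine, and $H_1$ is a closed subgroup scheme because $X'\to S''$ is representable.

By Chevalley's theorem [DG, II, §2, 3.5], the generic fibre of $H_1$ is the stabilizer of a line in a representation of the generic fibre of $G_1$. After shrinking $M$, this gives an immersion of $\mathbf B_MH_1$ into a projective bundle over $\mathbf B_MG_1$. The map $\mathbf B_MG_1\to S''$ is affine. Thus $X'\to S'$ is quasi-projective, and $X'$ is good by (F1) and Step 1. ∎

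## 6. Proofs of the main theorems

### Proof of Theorem A

If $S$ is of finite presentation over $\mathbb Z$, combine Theorem 5.1 with Corollary 3.6.

In general, we use Rydh's absolute noetherian approximation theorem [Ry4, Thm. A and Cor. C], together with [Ry2, Thm. D]. They give two statements.

- The stack $S$ is a limit of stacks $S_\lambda$ of finite presentation over $\mathbb Z$, with affine transition maps.
- The stack $X$ is closed in a stack $X_0$ that is representable, separated and finitely presented over $S$.

By standard limit results [Ry2, App. B], $X_0$ comes from an $S_\lambda$-space for some $\lambda$. Compactify that space and pull back to $S$. This gives a quasi-compact immersion of $X$ into a proper representable $S$-stack. Its image is the required $\overline X$. ∎

The preprint [Ry4] is used only in this last reduction. When $X$ and $S$ are finitely presented over a quasi-compact quasi-separated algebraic space, the approximation theorem [CLO, Thm. 1.2.2] suffices. In particular, Theorems C and D do not depend on [Ry4].

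### Proof of Theorem C

Corollary B gives an equivariant compactification $\overline X$ that is an algebraic space. We show that some equivariant $X$-admissible blow-up of $\overline X$ is a scheme. We use three known results.

1. If a smooth connected group $H$ acts on a normal variety, then $H\cdot W$ is quasi-projective for every affine open $W$ [Br, §2].
2. A normal quasi-projective variety with an action of a smooth group has a projective equivariant completion [Br, Thm. 2].
3. A separated algebraic space of finite type over a field is a scheme if it has a finite cover by a quasi-projective scheme [Ko1, Cor. 48].

Apply Lemma 2.1 to the étale map $[\overline X/G^0]\to[\overline X/G]$. It shows that every $G^0$-equivariant admissible blow-up is dominated by a $G$-equivariant one, which is projective over it. So we may assume $G$ connected.

Let $k$ be the ground field. Choose a finite extension $k'/k$ such that $H=(G_{k'})_{\rm red}$ is a smooth subgroup. For a $G$-space $V$, let $\nu:\widetilde V\to V$ be the normalization of $(V_{k'})_{\rm red}$. The group $H$ acts on $\widetilde V$, and $[\widetilde V/H]\to[V/G]$ is finite and surjective.

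Cover $X$ by finitely many affine open subschemes $X_i$. By (1), the open subscheme $W_i=H\cdot\nu^{-1}(X_i)$ of $\widetilde X$ is quasi-projective. The image of $[(\widetilde X\setminus W_i)/H]$ in $[X/G]$ defines a $G$-stable closed subscheme $C_i\subset X$. Since $H$ and $G_{k'}$ have the same underlying space, the support of $C_i$ is $\nu(\widetilde X\setminus W_i)$. This is disjoint from $X_i$, so $\bigcap_i C_i=\emptyset$.

Blow up the sum of the ideals of the closures $\overline C_i\subset\overline X$. This blow-up is equivariant and admissible, and afterwards $\bigcap_i\overline C_i=\emptyset$. The $G$-stable open subspaces $\overline X\setminus\overline C_i$ then cover $\overline X$. It suffices to find, for each of them, an equivariant admissible blow-up that is a scheme. We can then extend the centres by closure and blow up the product of their ideals.

Let $V=\overline X\setminus\overline C_i$ and $V^\circ=V\cap X$. The scheme $\nu^{-1}(V^\circ)$ is contained in $W_i$, so by (2) it has a projective $H$-equivariant completion. Corollary 2.3, applied over $\mathbf BH$, gives an equivariant admissible blow-up $Y\to\widetilde V$ with $Y$ quasi-projective.

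The map $[Y/H]\to[V/G]$ is proper, and it is finite over $[V^\circ/G]$. By Corollary 2.2(b), there is an equivariant admissible blow-up $V_1\to V$ such that the strict transform $[Y_1/H]\to[V_1/G]$ is finite. Here $Y_1$ is a blow-up of $Y$, so it is quasi-projective. It is closed in $G_{k'}\times^HY_1$, which is finite over $V_1$. Hence $Y_1\to V_1$ is finite, and it is surjective because its image contains $V^\circ$. By (3), $V_1$ is a scheme.

If $G$ is smooth and $X$ is a normal variety, we finally normalize $\overline X$. The action lifts, because normalization commutes with smooth base change. ∎

### Proof of Theorem D

By noetherian approximation, $G$ comes from a smooth separated group scheme $G_0$ of finite type over an integral scheme $B_0$ of finite type over $\mathbb Z$, through a dominant map $B\to B_0$. Apply Theorem 5.1 to
$$S=\mathbf B(G_0\times_{B_0}G_0),\qquad U=B_0,\qquad X=[G_0/(G_0\times_{B_0}G_0)]\cong\mathbf BG_0 .$$
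We obtain a non-zero invariant ideal $I$ on $G_0$, and an equivariant open immersion of $\mathrm{Bl}_IG_0$ into a projective $B_0$-scheme $P$.

By invariance, $I$ is pulled back from a non-zero ideal $\mathfrak a$ on $B_0$. So $\mathrm{Bl}_IG_0=G_0\times_{B_0}B_1$, where $B_1=\mathrm{Bl}_{\mathfrak a}B_0$. This gives an equivariant immersion $G_0\times_{B_0}B_1\to P\times_{B_0}B_1$ over $B_1$.

Since $B$ is Dedekind, $\mathfrak a\mathcal O_B$ is invertible, and $B\to B_0$ lifts to $B_1$. Pulling back gives an equivariant immersion $G\to P_B$. Let $\overline G$ be its closure. It is projective, it is flat because $G$ is flat and $B$ is Dedekind, and it is stable under the flat group scheme $G\times_BG$.

The action lifts to the normalization of $\overline G$, and $G$ is normal. So it remains to show that the normalization is finite. This is clear if $B$ is excellent.

Suppose that the generic fibre is an abelian variety. Then $\overline G=G$ outside finitely many closed points of $B$. Let $R$ be the local ring at one of these points, with uniformizer $\varpi$. Let $\operatorname{Spec}A$ be an affine open subscheme of $\overline G_R$, and let $A'$ be the integral closure of $A$ in the normal ring $A[1/\varpi]$.

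The ring $A\otimes_R\widehat R$ is excellent. It is reduced, being flat over $\widehat R$ with smooth generic fibre. Its normalization is therefore finite, and it contains $A'\otimes_R\widehat R$. By faithful flatness, $A'$ is finite over $A$. ∎
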